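\documentclass[a4paper]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[utf8]{inputenc}
\usepackage{enumitem}
\usepackage{hyperref}
\usepackage{a4wide}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}[lemma]{Definition}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{result}{Theorem}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cl}{\mathrm{Cl}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bary}{\mathrm{bar}}

\title{An automatic group with unsolvable conjugacy problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a torsion-free automatic group whose conjugator length function is not bounded by any computable function. Equivalently, its conjugacy problem is unsolvable. This answers a question that goes back to the beginnings of the theory of automatic groups. The group has a biautomatic subgroup of index six.
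\end{abstract}

\section*{Introduction}

For a finitely generated group $G$, the conjugator length $\cl_G(n)$ is the least $N$ such that any two conjugate elements of total length at most $n$ are conjugate by an element of length at most $N$. If $G$ has solvable word problem, then its conjugacy problem is solvable exactly when $\cl_G$ has a computable upper bound. We refer to the survey of Bridson, Riley and Sale \cite{BRS} for this and for background. Without further hypotheses there is almost no restriction on $\cl_G$. Vandeputte \cite{Van} and Goffer, Mihaila and Osin \cite{GMO} realised every non-decreasing function that is bounded or at least linear. Gillis and Wagner \cite{GW} realised every Dehn function by a finitely presented group.

It is thus natural to ask which geometric hypotheses do restrict $\cl_G$. For biautomatic groups it is at most exponential. For automatic groups, the existence of any computable bound, that is, the solvability of the conjugacy problem, is a long-standing question. It appears in \cite[\S2.5]{ECHLPT}, and is attributed to Gersten in \cite[Problem (H7)]{BMS}. The closest results concern three weaker conditions. There are groups with unsolvable conjugacy problem that are asynchronously automatic (Baumslag, Gersten, Shapiro and Short \cite{BGSS}), that are combable (Bridson \cite{Bri}), or that have quadratic Dehn function (Olshanskii and Sapir \cite{OS}).

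We answer the question in the negative.

\begin{result}\label{main}
There exists a torsion-free automatic group $G$ with unsolvable conjugacy problem. In particular, $\cl_G$ is not bounded above by any computable function.

Moreover, $G$ has a biautomatic subgroup of index $6$. It also has an infinite cyclic central subgroup whose quotient is an automatic group in which conjugacy is undecidable already for elements of order $6$.
\end{result}

Our group is the fundamental group of the mapping torus of a homeomorphism $\phi$ with $\phi^6=1$ of a compact polyhedron $M$. We show that $\pi_1M$ is a Helly group, using a metric which $\phi$ does not preserve. Automaticity passes to finite extensions, whereas solvability of the conjugacy problem need not \cite{CM}. The number $6$ comes from the construction by Conner and Floyd \cite{CF} of periodic maps of contractible spaces without fixed points. The idea that rescaled copies of a fixed-point-free action give infinitely many conjugacy classes is due to Leary and Nucinkis \cite{LN} and, for cyclic groups, to Leary \cite{Lea}.

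The proof has three steps, and each uses only the main statements of the earlier ones. In Section \ref{sec:symmetry} we turn the Conner--Floyd action into a $\phi$-invariant polyhedron in $\RR^n$ which is a $1$-Lipschitz retract for a weighted maximum norm. In Section \ref{sec:folding} we glue infinitely many rescaled copies of this polyhedron into a single compact one. In Section \ref{sec:machine} we use these copies as the memory of a counter machine.

\section{Preliminaries}

\subsection{Notation and basic definitions}

Automatic groups have solvable word problem, and a group with an automatic subgroup of finite index is automatic \cite{ECHLPT}. We use standard facts on non-positively curved cube complexes \cite{BH}. Our cube complexes have finite dimension but may be infinite. Polyhedra and piecewise linear (PL) maps in Euclidean space are rational. A \emph{box} is a product of compact intervals of positive length.

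Most of our spaces carry a homeomorphism whose sixth power is the identity. We always call it $\phi$, and the words \emph{invariant}, \emph{equivariant} and \emph{fixed} refer to it. Write $X_\phi$ for the mapping torus. If $A$ is simply connected, then $\pi_1A_\phi=\ZZ$, so an equivariant map $f:A\to X$ determines a free homotopy class $[f]$ of loops in $X_\phi$. This class is unchanged by equivariant homotopy, and by restriction to a simply connected invariant subspace. In particular, a fixed point $p$ determines a class $[p]$.

\begin{lemma}\label{fixed}
Let $\phi$ be an automorphism of a non-positively curved cube complex. If $[p]=[q]$ for two fixed points $p,q$, then they are joined by a path of fixed points.
\end{lemma}
\begin{proof}
The equality means that some lift of $\phi$ to the universal cover fixes a lift of $p$ and a lift of $q$. It then fixes the CAT(0) geodesic between them.
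\end{proof}

\subsection{Recap on Helly groups}

A connected graph is \emph{Helly} if any family of pairwise intersecting balls has a common vertex. We need three results on locally finite graphs.
\begin{enumerate}[label=(H\arabic*)]
\item\label{H1} A connected graph is Helly if its clique complex is simply connected and any family of pairwise intersecting maximal cliques has a common vertex \cite{CCHO}, \cite[Theorem 4.2]{CCGHO}.
\item\label{H2} If $H$ acts properly and cocompactly on a Helly graph, then $H$ and $H\times\ZZ$ are biautomatic, and the clique complex is finite-dimensional and contractible \cite[Theorems 1.3 and 1.5]{CCGHO}.
\item\label{H3} The \emph{thickening} of a CAT(0) cube complex, in which two vertices are adjacent when they lie in a common cube, is Helly \cite{BvdV}.
\end{enumerate}

\begin{definition}
Let $X'$ be a non-positively curved cube complex whose cubes are metrised as $\ell^\infty$-boxes with integer side lengths. A compact polyhedron $X\subset X'$ is \emph{tame} if some neighbourhood of $X$, contained in finitely many cubes, has a retraction $r$ onto $X$ which does not increase the length of paths.
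\end{definition}

\begin{proposition}\label{helly}
If $X$ is tame and connected, then $H=\pi_1X$ is torsion-free and $H\times\ZZ$ is biautomatic, as is $H$.
\end{proposition}
\begin{proof}
After subdividing and rescaling, all cubes are unit cubes, and every ball of radius $10$ centred in $X$ lies in the domain $N$ of $r$ and lifts isometrically to the universal cover of $X'$. Pull the universal cover $\tilde X$ back along $r$. We obtain a cover $\tilde N\supset\tilde X$ of $N$, and a retraction $r:\tilde N\to\tilde X$ commuting with $H$.

Let $\bary(x)$ be the barycentre of the smallest cube containing $x$. In a CAT(0) cube complex with the $\ell^\infty$ path metric,
\begin{equation}\label{round}
d(x,y)\leq1\quad\Longrightarrow\quad d(\bary(x),\bary(y))\leq1.
\end{equation}
Indeed, $d$ is the maximum of the distances in the trees dual to families of pairwise disjoint hyperplanes. The projections to these trees commute with $\bary$, and \eqref{round} is clear in a tree. Also, the graph of barycentres, with adjacency $d\leq1$, is the square of the thickening of the cubical subdivision. By \ref{H3}, its balls have the Helly property.

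Let $\Delta$ be the graph on the barycentres in $\tilde N$ within distance $2$ of $\tilde X$, with this adjacency. The group $H$ acts freely and cocompactly on $\Delta$. By \eqref{round}, the map $f=\bary\circ r:\Delta\to\Delta$ is simplicial. It commutes with $H$, so the sets $f^k(\Delta)$ stabilise, say for $k\geq k_0$, at the vertex set of an induced subgraph $\Gamma$. As $f$ permutes the finitely many free orbits of vertices of $\Gamma$, it is bijective on vertices. It is then injective, and so bijective, on orbits of oriented edges. Thus $f|_\Gamma$ is an automorphism, and $\varrho=(f|_\Gamma)^{-k_0}f^{k_0}$ is a simplicial retraction $\Delta\to\Gamma$.

Consider pairwise intersecting maximal cliques of $\Gamma$. The unit balls around their vertices pairwise intersect, so they contain a common barycentre $w$, which lies in $\Delta$. By maximality, $\varrho(w)$ belongs to all these cliques.

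Given $v,v'\in\Gamma$, join $r(v)$ to $r(v')$ in $\tilde X$, subdivide this path finely, and apply $\varrho\circ\bary$. This joins $f(v)$ to $f(v')$, so $\Gamma$ is connected. Given a loop $\gamma$ in $\Gamma$, realise its edges by geodesics and apply $r$. The resulting loop bounds a disc in $\tilde X$, which we triangulate finely and map by $\varrho\circ\bary$ to the clique complex of $\Gamma$. By \eqref{round}, the arc coming from one edge of $\gamma$ maps into a clique. Thus $f(\gamma)$ is null-homotopic, and so is $\gamma$.

By \ref{H1} the graph $\Gamma$ is Helly. No non-trivial element of $H$ stabilises a clique, so \ref{H2} gives the result.
\end{proof}

\section{Realising the symmetry}\label{sec:symmetry}

In this section $\phi$ acts on Euclidean spaces by permuting coordinates. Each of these spaces has two disjoint invariant sets of coordinates, the \emph{$s$-coordinates} and the \emph{$t$-coordinates}. The \emph{periods} are the translation adding $1$ to all $s$-coordinates and the translation adding $1$ to all $t$-coordinates. An object is \emph{periodic} if the periods preserve it. We write $\Pi$ for the subspace on which all $t$-coordinates vanish.

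\begin{proposition}\label{polyhedron}
There exist an invariant periodic polyhedron $W\subset\RR^n$, compact modulo the periods, and a periodic PL retraction $r:\RR^n\to W$ with the following properties.
\begin{enumerate}[label=(W\arabic*)]
\item\label{W1} The map $r$ is $1$-Lipschitz for a norm $\max_aw_a|x_a|$ with positive integer weights $w_a$.
\item\label{W2} Every point of $W$ is interior to arbitrarily small boxes $Q$ with rational corners such that $r(\phi^gQ)\subset\phi^gQ$ for all $g$. We call such boxes \emph{stable}.
\item\label{W3} The map $r$ sends a neighbourhood of $W\cap\Pi$ in $\Pi$ into $\Pi$, and $W\cap\Pi$ contains no fixed point.
\item\label{W4} There are simply connected invariant subspaces $D_0\subset D\subset W$ such that $D_0\subset\Pi$ and $D$ contains a fixed point $z_*$.
\end{enumerate}
\end{proposition}

We do not ask $r$ to be equivariant, nor the weights to be invariant.

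\subsection{A smooth model}

In the next lemma, $s$ and $t$ are the first two coordinates of $\RR^d$.

\begin{lemma}\label{tube}
For some $d$ there exist an invariant periodic open set $O\subset\RR^d$ and a periodic diffeomorphism $h=(h_1,h_2,h'):O\to\RR^2\times\{w\in\RR^{d-2}\mid|w|<2\}$ such that:
\begin{enumerate}[label=(\alph*)]
\item the set $\{|h'|\geq1/2\}$ and the restriction of $|h'|$ to it are invariant;
\item $h$ maps $O\cap\Pi$ onto $h(O)\cap\Pi$, and near $\Pi$ it is the product of this map with the identity of the $t$-axis;
\item there is no fixed point in $O\cap\Pi$, but there is one with $|h'|<1/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
We start as in \cite{CF}. Let $\phi(a,b)=(-a,e^{2\pi i/3}b)$ on $S^3\subset\mathbb C^2$. It has no fixed point. The normalisation of $(a,b)\mapsto(a^3,\bar b^2)$ is an equivariant self-map of degree $-6$. Modifying it equivariantly in a free orbit of six small balls, we obtain one of degree $0$. The mapping torus of this null-homotopic map projects to $S^1$ by an invariant homotopy equivalence. Equivariant simplicial approximation now gives a finite simplicial complex $T$ without fixed points and an invariant PL homotopy equivalence $T\to S^1$. Together with the standard realisation of $T$, this embeds $T$ equivariantly in $S^1_s\times[0,1]^e$.

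Put $Y=S^1_s\times S^1_t\times\RR^{e+5}$, with trivial action on the five new coordinates, and
\[
Z=(T\times S^1_t)\ \cup\ \bigl(S^1_s\times[\tfrac13,\tfrac23]\times[0,1]^e\bigr)\subset Y.
\]
This polyhedron contains the fixed point $(0,\frac12,0)$. The inclusion $Z\to Y$ is a homotopy equivalence of codimension at least $3$, and so is its restriction to $t=0$.

Let $N$ be an invariant smooth regular neighbourhood of $Z$ which is a product near $t=0$ and has no fixed point there. Let $N^+\supset N$ be the product of $S^1_s\times S^1_t$ with a large round ball. By general position and excision, $N^+\setminus\operatorname{int}N$ meets $t=0$ in an $h$-cobordism with fundamental group $\ZZ$. Cut along $t=0$, it becomes an $h$-cobordism of manifolds with boundary, with the same fundamental group. As $\mathrm{Wh}(\ZZ)=0$, the $s$-cobordism theorem \cite{Mil} trivialises the first, and its relative version extends the trivialisation over the second.

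Hence there is a diffeomorphism $N\to N^+$ which is homotopic to the inclusion and is a product near $t=0$. By uniqueness of collars, we may assume that it takes the parameter of an invariant collar of $\partial N$ to the radius. Reparametrise the radius and lift the interior of $N$ to the universal cover of $Y$.
\end{proof}

We next use all six translates of $h$ at once. Let $\tau$ be a smooth non-decreasing function which vanishes on $[0,1/2]$ and satisfies $\tau(a)=a^2$ for $a\geq3/4$. Put $m=7d$ and write points of $\RR^m$ as $y=(v^0,z,v^1,\dots,v^5)$, in this order, with entries in $\RR^d$. Let $\phi$ replace $z$ by $\phi z$ and $v^g$ by $v^{g+1}$, with indices modulo $6$. For a large constant $\Lambda$, define
\[
F(y)=\min\Bigl\{2,\ \tau(|h'(z)|)+\Lambda\sum_{g=0}^5|v^g-h(\phi^gz)|^2\Bigr\},
\]
with $F=2$ if $z\notin O$. This function is invariant and periodic. Let $F_k(y_1,\dots,y_k)$ be its minimum over the last $m-k$ coordinates. Note that $F_2=0$. We call $\{|F_k-1|\leq1/10\}$ the \emph{shell} of $F_k$.

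\begin{lemma}\label{estimates}
For large $\Lambda$ there is a constant $C$ such that the following hold for $3\leq k\leq m$. The sublevel sets of $F_k$ below $2$ meet lines in direction $k$ in bounded intervals. On its shell, $F_k$ is smooth, has no critical point, and satisfies
\begin{equation}\label{F1}
\sqrt{F_k-F_{k-1}}\leq C|\partial_kF_k|.
\end{equation}
On the intersection of the shells of $F$ and $F_k$,
\begin{equation}\label{F2}
|\nabla F-\nabla F_k|\leq C\sqrt{F-F_k}.
\end{equation}
\end{lemma}
\begin{proof}
Fix $v^0$. The set where $F<2$ lies in a ball of radius $O(\Lambda^{-1/2})$ around the unique solution of the equations $v^g=h(\phi^gz)$. The derivative $J$ of these equations in the remaining variables is uniformly invertible. On this ball the Hessian of the untruncated function is $2\Lambda J^TJ+O(\Lambda^{1/2})$, so that function is uniformly strongly convex there. Its partial minima are then smooth and strongly convex. This gives the assertion on intervals, and \eqref{F1}, for $k>d$. For $k\geq d$, let $y^*$ be the minimiser defining $F_k(y)$. Then $\nabla F_k(y)=\nabla F(y^*)$ and $|y-y^*|^2=O(F(y)-F_k(y))$, which gives \eqref{F2}.

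Next, $F_d(v)=\min\{2,\min_w(\tau(|w'|)+\Lambda|v-w|^2)\}$, where a prime denotes the last $d-2$ coordinates. This is a non-decreasing function of $|v'|$, and it equals $\frac{\Lambda}{1+\Lambda}|v'|^2$ on a neighbourhood of the shell. Thus $F_k(y)=F_d(y_1,\dots,y_k,0,\dots,0)$ for $k\leq d$. The assertions for these $k$ follow directly, where for \eqref{F2} we add the estimates for $F-F_d$ and $F_d-F_k$. Finally, a critical point of $F_k$ with $k>d$ would give a critical point of $F_d$ with the same value.
\end{proof}

\subsection{A polyhedral model}

A \emph{tower} is a periodic polyhedron given, for some order on the coordinates, by inequalities
\[
f_k(x_1,\dots,x_{k-1})\leq x_k\leq g_k(x_1,\dots,x_{k-1})\qquad(k\geq3),
\]
where $f_k\leq g_k$ are continuous PL functions on the set cut out by the earlier inequalities. In our towers the periods act cocompactly on the $(x_1,x_2)$-plane. A tower has a retraction $r$, which successively moves each coordinate to the nearest point of its interval. There is a constant $c$ with
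\[
|r_k(x)-r_k(x')|\leq\max\{|x_k-x'_k|,\ c\max_{i<k}|x_i-x'_i|\},
\]
so $r$ satisfies \ref{W1} for rapidly decreasing weights. Compare the description of injective subsets of $\ell^\infty$ in \cite{DP}. We need a tower which is also invariant.

Choose periodic PL functions $\chi_1,\dots,\chi_m\geq0$ on $\RR^m$ whose sum is at least $1$ near $F^{-1}(1)$, and such that the closed support of $\chi_i$ lies in $\{|F-1|<1/20,\ \partial_iF\neq0\}$. Then choose, in this order, a large constant $A$ and small rational numbers $\kappa$ and $\delta$. Put $\delta_k=\kappa^k\delta$. Implied constants do not depend on $\delta$.

For $3\leq k\leq m$, let $J_k(y_1,\dots,y_k)$ be a periodic PL function within $\delta^2$ of $F_k$, whose gradients on the shell are within $\delta^2$ of $\nabla F_k$. By averaging, we take $J_m$ invariant. Define
\[
K=\{y\in\RR^m\mid J_k(y)\leq1-\delta_k\text{ for }3\leq k\leq m\}.
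\]

\begin{definition}
A PL function is \emph{steep in direction $k$} at $y$ if, for the gradient $\xi$ of each linear piece at $y$ and each $\nu=\nabla F(y')$ with $|y'-y|\leq\delta^{3/4}$,
\begin{equation}\label{steep}
|\xi_k|\geq\max\{\delta^{2/3},\ 8\|\xi-\nu\|_1\}.
\end{equation}
In particular, $\nu_k$ is non-zero and has the sign of $\xi_k$.
\end{definition}

\begin{lemma}\label{Ktower}
The set $K$ is a tower. At a point of $K$ where $J_k=1-\delta_k$, the function $J_k$ is steep in direction $k$.
\end{lemma}
\begin{proof}
Take a line in direction $k$ over a point satisfying the earlier inequalities. The minimum of $F_k$ on it is at most $1-\delta_{k-1}+\delta^2$. By Lemma \ref{estimates}, the set $\{|F_k-1|\leq2\delta_k\}$ meets the line in two intervals, on which $|\partial_kF_k|\geq C^{-1}\sqrt{\delta_{k-1}/2}$. So $\{J_k\leq1-\delta_k\}$ meets the line in a non-empty interval. At its ends $J_k$ is strictly monotone, so the ends vary continuously and piecewise linearly.

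At a point of $K$ where $J_k=1-\delta_k$ we have $F-F_k\leq2\delta_k$. By \eqref{F2}, $|\xi-\nu|\leq C\sqrt{2\kappa\delta_{k-1}}+O(\delta^{3/4})$. This gives \eqref{steep} once $\kappa$, and then $\delta$, is small.
\end{proof}

We now interpolate between $K$ and the invariant set $\{J_m\leq1\}$. For $0\leq i\leq m$, put
\[
E_i=\max\Bigl\{J_m-1,\ \max_k(J_k-1+\delta_k)-\delta\sum_{l>i}\chi_l\Bigr\},\qquad N_i=\{E_i\leq0\}.
\]
Then $N_m=K$ and $0\leq E_i-E_{i-1}\leq\delta\chi_i$. Also $N_0=\{J_m\leq1\}$, because on this set $J_k-1+\delta_k$ is at most $\delta$, and is negative wherever $\sum\chi_l<1$. Call a pair $(a,b)\in N_{i-1}\times N_i$ \emph{$i$-linked} if $a$ and $b$ agree outside coordinate $i$ and
\begin{equation}\label{tie}
|a_i-b_i|\leq A\delta\chi_i\bigl(\tfrac{a+b}2\bigr).
\end{equation}

\begin{lemma}\label{links}
For $a\in N_{i-1}$, the points $b$ with $(a,b)$ $i$-linked form a non-empty interval whose ends are continuous PL functions of $a$. The same holds with the roles of $a$ and $b$ exchanged. If $\frac{a+b}2$ lies in the support of $\chi_i$, then $E_{i-1}$ and $E_i$ are steep in direction $i$ at $a$ and at $b$.
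\end{lemma}
\begin{proof}
Where the term containing $J_k$ attains the maximum defining some $E_j$, we have $F-F_k\leq2\delta$. By \eqref{F2}, all gradients of all $E_j$ on $\{|F-1|<1/20\}$ are therefore within $O(\sqrt\delta)$ of $\nabla F$. Near the support of $\chi_i$, the number $|\partial_iF|$ is bounded below independently of $\delta$. So there $E_{i-1}$ and $E_i$ are steep and strictly monotone in direction $i$.

The right side of \eqref{tie} has Lipschitz constant $O(\delta)$. Thus \eqref{tie} confines either point to an interval around the other, with continuous PL ends. Away from the support this interval is a point. It remains to show that linked points exist. Given $b\in N_i$, take $a=b$. Given $a\in N_{i-1}$, we have $E_i(a)\leq\delta\chi_i(a)$. Move $a_i$ by $\frac12A\delta\chi_i(a)$ against the sign of $\partial_iF$. This respects \eqref{tie}, and it ends in $N_i$ because $A$ is large.
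\end{proof}

\begin{proof}[Proof of Proposition \ref{polyhedron}]
Call $(y,x)\in\RR^m\times\RR^m$ \emph{linked} if for each $i$ the pair
\[
(x_1,\dots,x_{i-1},y_i,\dots,y_m),\quad(x_1,\dots,x_i,y_{i+1},\dots,y_m)
\]
is $i$-linked. Define
\[
W=\{(y,x^0,\dots,x^5)\in(\RR^m)^7\mid(\phi^gy,x^g)\text{ is linked for every }g\}.
\]
Let $\phi$ replace $y$ by $\phi y$ and $x^g$ by $x^{g+1}$. Then $W$ is invariant. By Lemmas \ref{Ktower} and \ref{links} and the invariance of $N_0$, it is a tower for the order
\[
x^0_1,\dots,x^0_m,\quad y_m,\dots,y_1,\quad x^1_1,\dots,x^1_m,\quad\dots,\quad x^5_1,\dots,x^5_m.
\]
Let $r$ be its retraction. Then \ref{W1} holds.

\ref{W2}. Let $p=(y,x^0,\dots,x^5)\in W$, let $\nu=\nabla F(y)$, and let $\rho>0$ be small. We describe a box $Q$ by the displacements from $p$ which it allows. The coordinate $y_l$ may move by $\rho$ against the sign of $\nu_l$, and by $\rho\delta^{3/4}$ in the other direction. If $\nu_l=0$, choose either sign. Each coordinate $x^g_i$ is paired by \eqref{tie} with one coordinate of $y$, and we allow it the same displacements, with one exception. If \eqref{tie} is an equality at $p$ with positive right side, then we translate the interval of $x^g_i$ by $\rho\delta^{4/5}$ towards the value of its partner.

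Consider an inequality in the description of the tower which is an equality at $p$ and bounds some coordinate from below. We claim that it holds on the entire face of $Q$ where that coordinate is largest, and likewise for upper bounds. Then, by induction on the coordinates, each interval used by $r$ on $Q$ meets the corresponding interval of $Q$. Hence $r(Q)\subset Q$ for small $\rho$.

For an inequality \eqref{tie} whose right side vanishes at $p$, the two intervals coincide, and the claim holds because $\chi_i\geq0$. If the right side is positive, it varies by $O(\rho\delta)$ on $Q$, which is less than the translation.

The other inequalities involve some $J_k$ or $E_i$. If the midpoint of an $i$-linked pair lies outside the support of $\chi_i$, then near $p$ that step is described by \eqref{tie} alone. In all remaining cases, the function is steep in the direction $k$ of the coordinate being bounded. It is evaluated within $O(\delta)$ of some $\phi^gy$, where the gradient of $F$ is $\nu$ with its coordinates permuted accordingly. On the face in question, coordinate $k$ has moved by at least $\rho/2$ against the sign of $\xi_k$. So, with the same permutation of $\nu$, the function has changed by at most
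\[
-\tfrac12\rho|\xi_k|+2\rho\delta^{3/4}\|\nu\|_1+2\rho\|\xi-\nu\|_1,
\]
which is negative by \eqref{steep}. This proves the claim. A small perturbation which keeps equal intervals equal makes the corners rational. Finally, $\phi^gQ$ is a box of the same kind around $\phi^gp$, so $Q$ is stable.

\ref{W3}. By Lemma \ref{tube}(b), near $\Pi$ the function $F$ depends on the $t$-coordinates only through squares of their differences. So on $\Pi$ its derivatives in these directions vanish. If $k$ is a $t$-coordinate, it follows that $\chi_k$ vanishes near $\Pi$, and by Lemma \ref{Ktower} that no inequality of $K$ bounding $k$ is an equality on $\Pi$. Near $W\cap\Pi$, the map $r$ thus keeps the $t$-coordinates of $x^0$ and copies them to the other $t$-coordinates. A fixed point in $W\cap\Pi$ would give a fixed point $z\in O\cap\Pi$, and there is none.

\ref{W4}. If $|h'(z)|\leq1/2$, then the point $y$ with $v^g=h(\phi^gz)$ satisfies $F(y)=0$. So $(y,y,\phi y,\dots,\phi^5y)\in W$. This embeds $\{|h'|\leq1/2\}$ equivariantly in $W$. Let $D$ be its image and $D_0$ the image of its slice $t=0$.
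\end{proof}

\section{Folding the scales}\label{sec:folding}

Replace $W$ by $W\times\RR^2$, with $\phi$ and $r$ acting trivially on the two new coordinates, which we call \emph{counters}. We still write $n$ for the dimension. In this section, distances in $\RR^n$ are taken in the unweighted maximum norm.

For a large integer $L$, distinct translates of $W$ by $L\ZZ^n$ are far apart. So $W$ gives a compact polyhedron $P$ in $\TT=\RR^n/L\ZZ^n$, and $r$ is defined near $P$. We also write $\Pi$ for the image of $\Pi$. On $W$, both $\phi x-x$ and the differences of $t$-coordinates are bounded, so \ref{W3} remains true in $\TT$. After magnifying by an even integer, we may assume that $L$ is even, that $r$ is defined within distance $1$ of $P$, and that all fixed points in $\Pi$ have distance more than $3$ from $P$.

For an integer $\lambda$ chosen below, put $\eps_j=\lambda^{-j}$. Let $\TT_k$ be $\TT$ cubulated with vertex set $\eps_k\ZZ^n$.

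\begin{proposition}\label{folding}
There is an equivariant cubical quotient $\pi:\bigsqcup_{k\geq1}\TT_k\to B'$ onto a non-positively curved cube complex with the following properties.
\begin{enumerate}[label=(B\arabic*)]
\item\label{B1} Cubes are identified only by translating and rescaling, in a way that preserves $P$ and the vanishing of each coordinate.
\item\label{B2} The union $B$ of the images of the copies of $P$ is a compact polyhedron.
\item\label{B3} For small $\eta$, the restrictions of $r$ to the $\eta\eps_k$-neighbourhoods of $P$ in $\TT_k$ descend to a retraction onto $B$ of a neighbourhood contained in finitely many cubes.
\item\label{B4} If a cube lying in $\Pi$ has invariant image, then each of its vertices is the only preimage of its image.
\end{enumerate}
\end{proposition}

We label the vertices hierarchically, in the spirit of the tilings of Robinson \cite{Rob} and of Durand, Romashchenko and Shen \cite{DRS}. Kari and Papasoglu \cite{KP} made such tilings compatible with non-positive curvature, and Lukkarila \cite{Luk} used theirs to mark a slanted line. Here each vertex carries one label for every scale. To keep the number of labels bounded near $P$, some are forgotten. This happens only inside stable boxes, so that $r$ survives the gluing.

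\subsection{Boxes and their victims}

Let $q$ be a positive integer. The \emph{picture} of a subset of $\TT$ at scale $1/q$ records, after magnification by $q$ and up to integer translation, the following data on that subset: the set $P$, the hyperplanes where a coordinate vanishes, and the displacements of the six maps $\phi^gr\phi^{-g}$ at points within distance $1/q$ of $P$.

After magnification, these data are described by affine functions whose linear parts come from a finite set and whose constant terms have bounded denominators. The displacements are bounded. So on a window of given size and position modulo $\ZZ^n$, only finitely many pictures occur, even as $q$ varies.

For each $p\in\RR^n/\ZZ^n$ and each picture on $p+[-\frac1{10},\frac1{10}]^n$, choose a box with rational corners inside this window, with $p$ in its interior. If $p$ lies in $P$ in the picture, take the box stable, using \ref{W2}. Otherwise take it disjoint from $P$. Intersections of stable boxes around $p$ are stable, so we can make these choices equivariantly. Take the boxes so small that those around distinct points of $\langle\phi\rangle p+\ZZ^n$ are disjoint, and that no face lies at a coordinate in $\frac12\ZZ$.

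The finitely many boxes at $p$ contain a common neighbourhood of $p$. By compactness, these neighbourhoods cover $\RR^n/\ZZ^n$ as $p$ runs over finitely many $\phi$-orbits. Number these orbits $1,\dots,b$ and call them \emph{colours}. Choose a multiple $\lambda\geq100$ of $4$ such that the corners of all their boxes lie in $\frac2\lambda\ZZ^n$.

For $j\geq0$, the \emph{boxes of level $j$} are the chosen boxes at scale $\eps_j$ around those points $\eps_jp\in P$ for which $p$ has a colour. We call $\eps_jp$ the \emph{anchor} of the box. The boxes of level $j$ are stable and cover $P$, and those of the same colour are disjoint.

The \emph{cells of level $j$} are the sets $c+\eps_j[-\frac12,\frac12)^n$ with $c\in\eps_j\ZZ^n$. We identify a cell with its centre and write $c_j(x)$ for the cell containing $x$. The hyperplanes bounding these cells are the \emph{walls of level $j$}. Walls and box faces of level $j$ lie at coordinates in $2\eps_{j+1}\ZZ\setminus\eps_j\ZZ$. Hence a hyperplane is used by at most one level, and is not used both as a wall and for a face.

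By induction on the level, we give some boxes a \emph{victim}, which is a smaller level. Put
\[
S_j(x)=\{0,\dots,j\}\setminus\{\text{victims of boxes of level less than $j$ containing $x$}\}.
\]
For a cell $c$ of level $j$, let $A(c)$ consist of those $i\in S_j(c)$ with $i\leq j-2$ for which no wall of level $i$ or $i+1$ passes through the centre. Put $R=nb+2n+2$. The victim of a box of level $j$ and colour $\gamma$, with anchor in $c$, is the $2\gamma R$-th smallest element of $A(c)$, if that exists. The construction is equivariant, and $S_j(x)$ always contains $0$, $j-1$ and $j$ when $j\geq1$.

\begin{lemma}\label{victims}
\begin{enumerate}[label=(\alph*)]
\item A box with victim $i$ meets no wall of level $i$ or $i+1$.
\item Distinct boxes with the same victim are disjoint.
\item There is a bound on $|S_j(x)|$ for all $j$ and all $x$ within $3\eps_j$ of $P$.
\end{enumerate}
For boxes of level less than $k$, the disjoint sets in (a) and (b) are at distance at least $2\eps_k$.
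\end{lemma}
\begin{proof}
A box of level $j$ with anchor in $c$ lies in the open cube $U=c+\eps_j(-1,1)^n$. A wall or box of smaller level which meets $U$ contains $c$. This gives (a), and shows that $S_j(c)\subset S_j(y)$ for $y\in U$.

A box of smaller level which contains $c$ but not $y$ has a face through $c$. Each of the $n$ hyperplanes through $c$ is used by one level at most, and at most $b$ boxes of that level contain $c$. Thus
\begin{equation}\label{variation}
|S_j(y)\setminus S_j(c)|\leq nb,\qquad|S_j(y)\setminus A(c)|\leq R.
\end{equation}
So at each point $y$ of a box of level $j$ and colour $\gamma$, its victim belongs to $S_j(y)$ and has rank between $2\gamma R$ and $(2\gamma+1)R$ there. It therefore differs from the victim of any other box of level at most $j$ containing $y$. This gives (b).

A point $x\in P$ lies in a box of level $j$. If $|S_j(x)|\geq(2b+1)R$, this box has a victim, and so $|S_{j+1}(x)|\leq|S_j(x)|$. Hence $|S_j(x)|\leq(2b+1)R$ for all $j$. Applying \eqref{variation} a bounded number of times gives (c). The last assertion holds because all walls and faces involved lie at coordinates in $2\eps_k\ZZ$.
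\end{proof}

\subsection{Types and states}

The \emph{$i$-phase} of a point is the open face of the grid $\frac12\eps_i\ZZ^n$ containing it, modulo $\eps_i\ZZ^n$. Two points in the same cell of level $i$ with the same $i$-phase have the same set $S_i$ and the same cells of all smaller levels. The \emph{window} of a cell $c$ of level $j$ is $c+\eps_j[-1,1]^n$.

\begin{definition}\label{type}
Each cell of level $0$ has a type of its own. Let $c,c'$ be cells of levels $j,j'\geq1$, and let $\theta$ be the map $c+\eps_ju\mapsto c'+\eps_{j'}u$. The cells have the same \emph{type} if:
\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} $c/\eps_j\equiv c'/\eps_{j'}\pmod{2\lambda}$;
\item\label{T2} $\theta$ identifies the pictures of their windows at scales $\eps_j$ and $\eps_{j'}$;
\item\label{T3} there is an increasing bijection $\beta$ between sets of levels such that $\beta S_j(y)=S_{j'}(\theta y)$ for every $y$ in the window. Moreover, for $i_1\leq i$ in $S_j(y)$, the $i$-phase of $y$ is the $\beta i$-phase of $\theta y$, and the rank of $i_1$ in $S_i(y)$ is the rank of $\beta i_1$ in $S_{\beta i}(\theta y)$.
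\end{enumerate}
The \emph{state} of a vertex $x\in\TT_k$ is the list of the types of the cells $c_i(x)$ with $i\in S_k(x)$, in order of increasing $i$. The levels themselves are not recorded.
\end{definition}

\begin{lemma}\label{heredity}
Let $c,c'$ have the same type through $\theta$ and $\beta$. Let $a$ be a cell of level $j+1$ whose centre is within $\frac23\eps_j$ of $c$. Then $a$ and $\theta a$ have the same type through $\theta$ and $\beta$, extended by $j+1\mapsto j'+1$.
\end{lemma}
\begin{proof}
We may assume $j\geq1$. Conditions \ref{T1} and \ref{T2} are inherited. The boxes of level $j$ meeting the window of $a$, and their colours, are determined by the picture of the window of $c$. Their anchors lie in cells $c_1$ centred in that window. By Lemma \ref{victims}(a), the set $A(c_1)$ is obtained from $S_j(c_1)$ by deleting the last two entries, each entry with a wall through $c_1$, and the predecessor of each such entry. So by \ref{T3} the victims correspond under $\beta$, and then so do the sets $S_{j+1}$. The assertions on phases and ranks follow.
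\end{proof}

Call two vertices of $\TT_k$ \emph{neighbours} if their distance is at most $\eps_k$.

\begin{lemma}\label{neighbours}
Let $x\in\TT_k$ and $x'\in\TT_{k'}$ have the same state, and let $\theta,\beta$ come from its last entry. Let $y$ be a neighbour of $x$ and let $i\in S_k(y)$. Then $c_i(y)$ and $c_{\beta i}(\theta y)$ have the same type if either
\begin{enumerate}[label=(\alph*)]
\item $i\in S_k(x)$, or
\item $i\in S_k(y_1)$ for a neighbour $y_1$ of $x$ which has the same state as $\theta y_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) The cells $c_i(x)$ and $c_{\beta i}(x')$ have the same type. The phases show that the vector $(c_i(y)-c_i(x))/\eps_i$ equals its primed counterpart. We are done if it is zero, or if $i=0$. Otherwise $i=k$, or $x$ is within $\eps_k$ of a wall of level $i$. In both cases $i-1\in S_k(x)$, by Lemma \ref{victims}, and likewise $\beta i-1\in S_{k'}(x')$. So $c_{i-1}(x)$ and $c_{\beta i-1}(x')$ have the same type. By \ref{T1}, the cells $c_i(x)$ and $c_{\beta i}(x')$ have the same position relative to them. Now apply Lemma \ref{heredity}.

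(b) We may assume $i\notin S_k(x)$. Then $x$ lies in a box with victim $i$, so $c_i(y)=c_i(y_1)$ by Lemma \ref{victims}. The same holds on the primed side.
\end{proof}

\begin{lemma}\label{splice}
Suppose that the states of $x$ and $x'$ have the same last entry, hence the same length, and the same $p$-th entry. Then some vertex has a state which agrees with that of $x'$ up to position $p$, and with that of $x$ from position $p$ on.
\end{lemma}
\begin{proof}
Let $x\in\TT_k$, let $\beta$ come from the last entry, and let the $p$-th entries have levels $i$ and $i'=\beta i$. Let $c_i(x)$ and $c_{i'}(x')$ have the same type through $\theta_1$ and $\beta_1$. Then $x''=\theta_1x$ is a vertex of $\TT_{k''}$, where $k''=k-i+i'$. Iterating Lemma \ref{heredity}, we find that $S_{k''}(x'')=\beta_1S_k(x)$, and that the states of $x''$ and $x$ agree from position $p$ on.

The points $x''$ and $x'$ lie in the same cell of level $i'$. They have the same $i'$-phase, namely the $i$-phase of $x$. So they have the same set $S_{i'}$ and the same cells of smaller levels. For $i_1<i$ in $S_k(x)$, both $\beta_1i_1$ and $\beta i_1$ have, in this set, the rank that $i_1$ has in $S_i(x)$. They are therefore equal, and the states of $x''$ and $x'$ agree up to position $p$.
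\end{proof}

\begin{proof}[Proof of Proposition \ref{folding}]
Identify two cubes if they span the same coordinate directions and corresponding vertices have the same states. This defines $B'$, on which $\phi$ acts. Property \ref{B1} follows from \ref{T2}. By Lemma \ref{victims}(c) and the finiteness of the set of pictures, the vertices within $2\eps_k$ of $P$ have only finitely many states. This gives \ref{B2} and the finiteness in \ref{B3}.

\emph{Links are simplicial.} Let $x,y$ be vertices of a cube. A box which contains $x$ and the ends of all edges of the cube at $x$ also contains $y$. So by Lemma \ref{victims}(b), each $i\in S_k(y)$ lies in $S_k(y_1)$ for one of these points $y_1$. By Lemma \ref{neighbours}, the image of a cube is then determined by the images of its edges at $x$.

\emph{Links are flag.} Let $e_1,\dots,e_q$ be edges at a vertex of $B'$ which pairwise span squares. Their directions $u_1,\dots,u_q$ lie along distinct axes. For a preimage $x\in\TT_k$ of the vertex, put $x_l=x+\eps_ku_l$. We need a preimage for which each $[x,x_l]$ maps to $e_l$. If $S_k(x_l)\subset S_k(x)$, this holds for every preimage by Lemma \ref{neighbours}(a). We discard such edges, and assume that each $[x,x_l]$ leaves a box of level less than $k$.

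In each direction $u_l$, the point $x$ then lies on a hyperplane used for a face, and $x_l$ lies on a hyperplane used by no level less than $k$. Put $y=x+\eps_k\sum u_l$. It follows that $x$, $y$ and the $x_l$ have the same cells of levels less than $k$. With Lemma \ref{victims}(b), it also follows that
\[
S_k(x)\subset S_k(y)=\textstyle\bigcup_lS_k(x_l).
\]
Thus the states of $x$ and of the $x_l$ arise from that of $y$ by deleting some entries and replacing the last one. By \ref{T3} and Lemma \ref{heredity}, the way this is done depends only on the last two entries of the state of $y$. These two entries do not depend on the preimage $x$, by Lemma \ref{neighbours}(a).

Each other entry of the state of $y$ is prescribed by at least one $e_l$. Since the edges pairwise span squares, any two prescriptions are met by a common preimage. Applying Lemma \ref{splice} successively at $p=2,3,\dots$, we obtain a vertex $y$ meeting all of them. The corresponding vertex $x$ is the required preimage. Hence $B'$ is non-positively curved.

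\ref{B3}. Choose $\eta$ so that $r$ moves points within $\eta\eps_k$ of $P$ by less than $\eps_k$. By \ref{T2}, these neighbourhoods of $P$ are preserved by the identifications. Let $\theta$ identify a cube $C$ with another cube, and let $p\in C$ be such a point. By \ref{T2} we have $r(\theta p)=\theta r(p)$. So we must show that each vertex $y$ of the smallest cube containing $r(p)$ has the same state as $\theta y$.

The vertex $y$ is a neighbour of a vertex $x$ of $C$. Suppose that some $i\in S_k(y)$ lies in $S_k(y_1)$ for no vertex $y_1$ of $C$. By Lemma \ref{victims}(b), the cube $C$ lies in a single box $Q$ with victim $i$. As $Q$ is stable, it contains $r(p)$, and hence $y$. This contradicts $i\in S_k(y)$. So Lemma \ref{neighbours} applies to every $i\in S_k(y)$, as required.

\ref{B4}. Let $x$ be the lowest vertex of the cube. Then $x$ and $\phi x$ have the same state, so the centre of $c_0(x)$ is a fixed point in $\Pi$. It is at distance more than $3$ from $P$. Hence no box meets the cell $c_0(y)$ of any vertex $y$ of the cube. The state of a vertex in such a cell has an entry for every level. It determines $k$, and by \ref{T1} it determines the vertex.
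\end{proof}

\section{The machine}\label{sec:machine}

A deterministic counter machine has finitely many states. In each non-halting state it either increments a counter, or tests a counter for zero and decrements it if it is non-zero. By Minsky's theorem \cite{Min}, there is a machine with two counters for which halting from the counter values $(e,0)$ is undecidable.

We use a machine with four counters and initial state $q_0$. It moves the content of counter $1$ to counter $3$ and runs Minsky's machine on counters $3$ and $4$. If that halts, it empties these counters and enters a unique halting state. Counter $2$ is never used. The set $\mathcal H$ of those $e$ for which it halts from $(q_0;e,0,0,0)$ is not computable. Fix $e_0\in\mathcal H$.

A vertex of $\TT_k$ has two counter values in $\{0,\dots,L\lambda^k-1\}$, measured in units of $\eps_k$. So a vertex of $\TT_k\times\TT_l$ has four. These values are not defined on $B'\times B'$, but by \ref{B1} their vanishing is.

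Let $V'\subset B'$ be the union of the images of those cubes in $\Pi$ on which both counters are constant, and put $V=V'\cap B$. For a counter $a$, consider the cubes of $B'\times B'$ coming from $\Pi\times\Pi$ on which $a$ is the only non-constant counter and does not vanish on the top face. Their midcubes transverse to $a$ form a cube complex $C_a$. Pushing to the bottom and top faces gives two maps $C_a\to V'\times V'$. Since links in $B'\times B'$ are flag, all these complexes are non-positively curved and the maps are local isometries.

\begin{definition}
Let $M'$ be obtained from one copy of $V'\times B'$, and a copy of $V'\times V'$ for each state of the machine, by attaching the following cylinders.
\begin{itemize}
\item For an increment of $a$ from state $q$ to state $q'$, attach $C_a\times[0,1]$ by the bottom map at $q$ and the top map at $q'$. For a decrement, exchange the two maps.
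\item For a transition from $q$ to $q'$ taken when $a$ is zero, attach by inclusions the cylinder on the part of $V'\times V'$ where $a$ vanishes.
\item Join $V'\times B'$ to the copy at $q_0$ by the cylinder on the part of $V'\times V'$ where counters $3$ and $4$ vanish.
\end{itemize}
Let $M\subset M'$ consist of the points coming from $P\times P$.
\end{definition}

\begin{lemma}\label{tame}
The complex $M'$ is non-positively curved, and $M$ is an invariant tame polyhedron in it.
\end{lemma}
\begin{proof}
All attaching maps are equivariant local isometries, and $M$ is compact by \ref{B2}. Give edges in direction $a$ the length $w_a$ from \ref{W1}, and give counter and cylinder directions length $1$. Take the retraction of \ref{B3} on both factors and the identity along cylinders. For small $\eta$ it preserves each piece, by \ref{W3}. It commutes with the attaching maps, because $r$ neither changes the counters nor depends on them. By \ref{W1}, it does not increase lengths.
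\end{proof}

Regard $D_0\subset D$ from \ref{W4} as having counter values $(a,a')$ in $\TT_k$. This gives equivariant maps $\iota_{k,a,a'}:D\to B$ which send $D_0$ into $V$. The fixed set of $B$ is a compact polyhedron. So one of its components contains $\iota_{l,0,0}(z_*)$ for infinitely many $l$. Choose a rational point $*$ in that component. For $e<L\lambda^k$, let $u_{k,e}$ be the free homotopy class in $M_\phi$ determined by
\[
D_0\longrightarrow V\times B\subset M,\qquad z\longmapsto(\iota_{k,e,0}(z),*).
\]

\begin{proposition}\label{simulation}
If $e,e_0<L\lambda^k$, then $u_{k,e}=u_{k,e_0}$ if and only if $e\in\mathcal H$.
\end{proposition}
\begin{proof}
Suppose that $e\in\mathcal H$. Choose $l$ such that $\iota_{l,0,0}(z_*)$ lies in the component of $*$, and such that $L\lambda^l$ exceeds all counter values in the runs from $e$ and from $e_0$. Then $u_{k,e}$ is the class of $\iota_{k,e,0}\times\iota_{l,0,0}$ on $D_0\times\{z_*\}$. It is therefore also its class on $D_0\times D$, and on $D_0\times D_0$.

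The last map slides equivariantly along the initial cylinder to the copy at $q_0$. Each step of the run then slides it along a further cylinder to the corresponding map with the new counter values. We end with $\iota_{k,0,0}\times\iota_{l,0,0}$ at the halting state. The run from $e_0$ ends with the same map, so $u_{k,e}=u_{k,e_0}$.

For the converse we work in $M'$. By \ref{B4}, the counter values are well defined and locally constant on the fixed set of $V'$. So a fixed point in the copy at $q$ has a configuration $(q;a_1,a_2,a_3,a_4)$. To a fixed point of $V'\times B'$ we assign the configuration $(q_0;a_1,a_2,0,0)$. At the two ends of a fixed segment running along a cylinder, the configurations are equal or differ by one step of the machine. Here no counter wraps around, by the condition on the top faces in $C_a$. As the machine is deterministic, whether it halts from the assigned configuration is constant on each path component of the fixed set of $M'$.

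The map defining $u_{k,e}$ extends equivariantly, as a map into $M'$, to the affine subspace of $\RR^n$ with vanishing $t$-coordinates and counter values $(e,0)$. This subspace contains a fixed point. So in $M'_\phi$ we have $u_{k,e}=[p_e]$, where $p_e$ is a fixed point with configuration $(q_0;e,0,0,0)$. If $u_{k,e}=u_{k,e_0}$, then by Lemma \ref{fixed} the points $p_e$ and $p_{e_0}$ lie in the same component of the fixed set. Hence $e\in\mathcal H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The boxes of Section \ref{sec:folding} are specified by a finite table of rational data. So the state of a vertex of $\TT_k$ near $P$ can be computed. The class $u_{k,e}$ is represented by the image of one fixed rational PL path in $W\cap\Pi$ from a point to its image under $\phi$, with the counters set to $(e,0)$. Thus we can compute edge loops representing $u_{k,e}$ and $u_{k,e_0}$ in a fixed triangulation of the compact polyhedron $M_\phi$.

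These loops lie in mapping tori of invariant components of $M$, of which there are finitely many. Take $k=e+e_0+1$. As $\mathcal H$ is not computable, Proposition \ref{simulation} shows that for some invariant component $M_0$, conjugacy among the elements $u_{k,e}$ lying in $G=\pi_1((M_0)_\phi)$ is undecidable.

Put $H=\pi_1M_0$. By Lemma \ref{tame} and Proposition \ref{helly}, the group $H$ is torsion-free, and $H$ and $H\times\ZZ$ are biautomatic. So $G=H\rtimes\ZZ$ is torsion-free. As $\phi^6=1$, the mapping torus has the six-fold cover $M_0\times S^1$. Hence $G$ contains $H\times\ZZ$ with index $6$, and is automatic. Its word problem is solvable, so $\cl_G$ has no computable upper bound.

Finally, let $\zeta$ be the class of the circle factor. Each $u_{k,e}$ in $G$ satisfies $u_{k,e}^6=\zeta$, and generates $G$ together with $H$. So $\zeta$ is central. The quotient $G/\langle\zeta\rangle$ contains $H$ with index $6$, so it is automatic, and the elements $u_{k,e}$ have order $6$ in it. They all map to $1$ in $G/H=\ZZ$, while $\zeta$ maps to $6$. Two of them are therefore conjugate in the quotient exactly when they are conjugate in $G$.
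\end{proof}

\end{document}
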